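\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\calX}{\mathcal X}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Lie}{\mathrm{Lie}}
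\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\,d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title[The rank-one theorem on RCD spaces and sub-Riemannian manifolds]{The rank-one theorem for \textit{BV} functions on $\RCD(K,\infty)$ spaces and sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Alberti's rank-one theorem on every $\RCD(K,\infty)$ space and on every sub-Riemannian manifold. No bound on the dimension is needed in the first case, and neither a group structure nor equiregularity is needed in the second. The theorem was previously known on finite-dimensional $\RCD$ spaces and on Carnot groups. Both proofs use the heat flow in place of blow-ups. Under a lower Ricci bound we obtain a quantitative form of the theorem with an absolute constant, and the argument is also a short proof of the Euclidean statement.

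We then answer a question of Don, Massaccesi and Vittone on $BV$ functions along general vector fields. The rank-one theorem holds for every family of real-analytic vector fields, but it fails for a pair of smooth, linearly independent vector fields on $\R^3$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The structure theory of functions of bounded variation in $\R^n$ rests on a few theorems. Those of De~Giorgi and Federer describe the boundary of a set of finite perimeter. For a vector-valued function $u$ with polar decomposition $Du=\Sigma^u|Du|$, the central statement is the \textit{rank-one theorem}: the matrix $\Sigma^u$ has rank one almost everywhere with respect to the singular part of $|Du|$. It was conjectured by De~Giorgi and Ambrosio \cite{DGA} and proved by Alberti \cite{Alb}, and it underlies the relaxation theory of vectorial functionals with linear growth \cite{ADal}. Further proofs are due to De~Philippis and Rindler \cite{DPR} and to Massaccesi and Vittone \cite{MV}.

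Koltai and V\"olkner \cite{KV} recently gave an intrinsic account of polar vector fields and of the theorems of De~Giorgi and Federer on arbitrary Riemannian manifolds. They proceed by localization to charts, and the rank-one theorem passes to Riemannian manifolds in the same way. This is no longer possible when the manifolds are allowed to degenerate. If the Ricci curvature stays bounded below while the dimension grows, the limits are $\RCD(K,\infty)$ spaces, which need not be locally compact. If the dimension is fixed and the metric blows up transversally to a bracket-generating distribution, the limits are sub-Riemannian manifolds, where $BV$ functions need not have bounded variation in any chart. Polar vector fields exist in both settings, and one would like to know whether they still have rank one.

\medskip
Each of these settings has its own literature. For \textit{spaces with a lower Ricci bound}, Antonelli, Brena and Pasqualetto \cite{ABP} proved the theorem on $\RCD(K,N)$ spaces with $N<\infty$. Their proof uses blow-ups and the rectifiability of reduced boundaries, and they point out that it does not readily extend to $N=\infty$, where doubling and tangent spaces are unavailable. For \textit{$BV$ functions along vector fields}, Don, Massaccesi and Vittone \cite{DMV} asked whether the theorem holds for an arbitrary family of linearly independent vector fields. They proved it in a class of Carnot groups that contains all Heisenberg groups but the first. De~Philippis, Gervani, Massaccesi and Vittone \cite{DGMV} have now settled the case of all Carnot groups by extending the theory of $\mathscr A$-free measures from \cite{DPR}. A different metric analog of the theorem, phrased in terms of quasiconformality, was studied by Lahti \cite{Lah} in Ahlfors regular spaces.

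\medskip
In this paper we prove the rank-one theorem on \textit{all} $\RCD(K,\infty)$ spaces (Theorem~\ref{thm:RCD}) and on \textit{all} sub-Riemannian manifolds, of any step and possibly of varying rank (Theorem~\ref{thm:SR}). We also show that the question of \cite{DMV} has a positive answer for real-analytic vector fields (Corollary~\ref{cor:analytic}) and a negative answer for smooth ones (Theorem~\ref{thm:counter}). The positive results use neither tangent spaces nor rectifiability. Instead, the singular part of the derivative is detected through its concentration under the heat flow at small times.

Section~\ref{sec:prelim} fixes the definitions and lists the results that we quote. The remaining sections have the following content.

\medskip
\textit{The rank-one theorem under a lower Ricci bound.}
By Bochner's inequality, the heat flow dissipates total variation at a rate given by the gap in Kato's inequality. In Section~\ref{sec:RCD} we observe that, because Hessians are symmetric, this gap controls the full Hessian wherever the differential has rank two (Lemma~\ref{lem:Kato}). The dissipation therefore survives if we lower the integrand on large matrices of rank two (Proposition~\ref{prop:mono}). This gives an explicit modulus of absolute continuity for the rank-two part of the derivative, with no dependence on the dimension (Theorem~\ref{thm:quant}). Refined Kato inequalities were used to prove absolute continuity already by Stein and Weiss \cite{SW}, and our use of a special integrand is in the spirit of Burkholder's method \cite{Bur}. Related ideas appear in the martingale model of Alberti's theorem in \cite{ASW}, and in \cite{AA}, where the Euclidean theorem of \cite{DPR} is derived from the construction of an $\mathscr A$-quasiconvex function.

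\medskip
\textit{Singular parts of measures and subelliptic equations.}
Sub-Riemannian manifolds have no lower Ricci bound in general, so a different mechanism is needed. In Section~\ref{sec:singular} we show that if a power of the sub-Laplacian of a measure $\phi$ is a sum of derivatives, of the same order, of other measures, then their singular parts dominate that of $\phi$ (Theorem~\ref{thm:singular}). The idea of using weak-type estimates for singular integrals comes from \cite{DPR}. We replace the blow-up argument of that paper by the reverse weak-type inequality for the maximal function, for which see \cite{BNS} in the Euclidean case.

\medskip
\textit{The rank-one theorem on sub-Riemannian manifolds.}
Section~\ref{sec:SR} supplies the equation to which Theorem~\ref{thm:singular} is applied. It comes from an identity for noncommuting polynomials (Lemma~\ref{lem:algebra}), which holds up to lower-order terms for all vector fields satisfying H\"ormander's condition. In particular, the manifold is never approximated by a group.

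\medskip
\textit{Vector fields without H\"ormander's condition.}
In Section~\ref{sec:general} we treat real-analytic vector fields by slicing. We then construct $a\in C^\infty(\R)$ such that the rank-one theorem fails for the pair $\partial_x$, $\partial_y+a(x)\partial_z$. For $a(x)=x$ this pair defines the first Heisenberg group, and for constant $a$ it commutes.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $\nu^s$ for the singular part of a measure $\nu$ with respect to the reference measure of the space. Weak convergence of finite measures is understood in duality with bounded continuous functions.

\subsection{The rank-one property}
Let $(\calX,d,\mm)$ be a complete and separable metric space with a Borel measure of full support that is finite on bounded sets. For $u\in L^1(\mm)$ and open $U\subset\calX$ set
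\[
|Du|(U):=\inf\Big\{\liminf_n\int_U\lip u_n\dd\mm:\ u_n\in \mathrm{Lip}_{\rm loc}(U),\ u_n\to u\text{ in }L^1(U)\Big\},
\]
where $\lip$ denotes the slope. One writes $u\in BV(\calX)$ if $|Du|(\calX)<\infty$, and then $|Du|$ extends to a finite Borel measure. We use the following standard facts, see \cite{Mir,ADM,BG}.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} One has $|D(u+v)|\le|Du|+|Dv|$, and $u\mapsto|Du|(\calX)$ is lower semicontinuous in $L^1$. If $f\in W^{1,2}\cap L^1$ and $|\nabla f|\in L^1$, then $|Df|\le|\nabla f|\mm$.
\item\label{B2} For bounded $u\in BV(\calX)$ there are uniformly bounded Lipschitz functions $u_n$ with bounded support such that $u_n\to u$ in $L^1$ and $(\lip u_n)\mm\to|Du|$ weakly.
\item\label{B3} By the coarea formula, the truncations $u_R=\max(-R,\min(u,R))$ of $u\in BV(\calX)$ satisfy $|D(u-u_R)|(\calX)\to0$ as $R\to\infty$.
\end{enumerate}

Let $u=(u^1,\dots,u^\ell)\in BV(\calX;\R^\ell)$ and $\mu:=\sum_j|Du^j|$. Outside a single $\mu$-nullset, the densities of the measures $|D(\xi\cdot u)|$, $\xi\in\mathbb Q^\ell$, with respect to $\mu$ are subadditive and homogeneous in $\xi$ and bounded by $|\xi|$. They thus extend to seminorms $N_x$ on $\R^\ell$ with
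\[
|D(\xi\cdot u)|=N(\xi)\,\mu\quad\text{for all }\xi\in\R^\ell,
\]
and $N_x\neq0$ for $\mu$-almost every $x$.

\begin{definition}\label{def:rankone}
The function $u$ has the \textit{rank-one property} if the kernel of $N_x$ is a hyperplane for $\mu^s$-almost every $x$. Equivalently, there is a Borel map $\eta:\calX\to\R^\ell$ with
\[
|D(\xi\cdot u)|^s=|\xi\cdot\eta|\,\mu^s\quad\text{for all }\xi\in\R^\ell.
\]
For $\ell=2$, the \textit{minimal variation} of $u$ is the measure $|Du|_{\min}:=\big(\min_{|\xi|=1}N(\xi)\big)\mu$. It is the largest measure that lies below $|D(\xi\cdot u)|$ for all unit vectors $\xi$.
\end{definition}

\begin{remark}\label{rmk:pairs}
\begin{enumerate}[leftmargin=*]
\item On Riemannian manifolds \cite{KV} and on $\RCD$ spaces \cite{BG} there is a polar field $\Sigma^u=(\Sigma^1,\dots,\Sigma^\ell)$, and $N_x(\xi)$ is a positive multiple of $|\sum_j\xi_j\Sigma^j(x)|$. Definition~\ref{def:rankone} then says that the vectors $\Sigma^j(x)$ span a line, which is the formulation of \cite{Alb,ABP}.
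\item The kernel of $N_x$ has codimension at least two if and only if $N_x$ is a norm on some coordinate plane. Hence $u$ has the rank-one property if and only if $|D(u^i,u^j)|_{\min}\ll\mm$ for all $i<j$.
\end{enumerate}
\end{remark}

\subsection{Calculus on \texorpdfstring{$\RCD(K,\infty)$}{RCD} spaces}\label{sec:RCDcalculus}
The space $(\calX,d,\mm)$ is an $\RCD(K,\infty)$ space if the relative entropy is $K$-convex along Wasserstein geodesics and $W^{1,2}$ is a Hilbert space \cite{AGS,AGMR}. We set $\kappa:=\max(-K,0)$ and denote the heat semigroup by $P_t=e^{t\Delta}$. Only the following consequences of the definition are needed.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The semigroup is symmetric, Markovian and mass preserving. For $f\in L^\infty$ and $t>0$, the function $P_tf$ has a Lipschitz representative, with constant at most $e^{\kappa t}(2t)^{-1/2}\|f\|_\infty$. For a finite measure $\nu$, the identity $\int fP_t\nu\dd\mm=\int P_tf\dd\nu$ defines $P_t\nu\in L^1(\mm)$, and $(P_t\nu)\mm\to\nu$ weakly as $t\downarrow0$. See \cite{AGS,AGMR}.
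\item\label{R2} For $f\in W^{1,2}$ one has $|\nabla P_tf|\le e^{\kappa t}P_t|\nabla f|$, see \cite{Sav}.
\item\label{R3} Call $f\in D(\Delta)$ a \textit{test function} if $f,|\nabla f|\in L^\infty$ and $\Delta f\in W^{1,2}$. Examples are $P_tv$ with $v\in L^2\cap L^\infty$ and $t>0$. A test function has a symmetric Hessian, which depends linearly on $f$ and whose Hilbert--Schmidt norm $|\Hess f|$ lies in $L^2$. For test functions $f,g$ one has $\ip{\nabla f}{\nabla g}\in W^{1,2}$ and
\[
\nabla\ip{\nabla f}{\nabla g}=(\Hess f)\nabla g+(\Hess g)\nabla f.
\]
Moreover, for $0\le b\in W^{1,2}\cap L^\infty$, Bochner's inequality holds in the form
\begin{equation}\label{eq:Bochner}
2\int b\ip{\nabla f}{\nabla\Delta f}\dd\mm\le-\int\Big(\ip{\nabla b}{\nabla|\nabla f|^2}+2b|\Hess f|^2-2\kappa b|\nabla f|^2\Big)\dd\mm .
\end{equation}
See \cite{Sav} and \cite[Section 3.3]{Gig}.
\end{enumerate}
Since $|\nabla|\nabla f|^2|\le2|\Hess f||\nabla f|$ is integrable, Lipschitz cut-offs extend \eqref{eq:Bochner} to bounded $b\ge0$ that differ from an element of $W^{1,2}$ by a constant. The tangent module is separable and thus admits countable measurable orthonormal frames \cite[Section 1.4]{Gig}. At almost every point we may therefore treat gradients as vectors in a separable Hilbert space, and Hessians as symmetric Hilbert--Schmidt operators on it.

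\subsection{\texorpdfstring{$BV$}{BV} functions along vector fields}
Let $M$ be a smooth manifold with a smooth positive measure $\vol$. We write $|E|=\vol(E)$. Let $X=(X_1,\dots,X_m)$ be smooth vector fields, which need not be linearly independent. A differential operator $D$ acts on a measure $\nu$ by $\ip{D\nu}{\varphi}=\int D^*\varphi\dd\nu$, where $D^*$ is the formal adjoint, and a function $u$ is identified with the measure $u\,\vol$.

A function $u\in L^1_{\rm loc}(M;\R^\ell)$ belongs to $BV_{X,\rm loc}(M;\R^\ell)$ if all $X_iu^j$ are Radon measures. We then denote by
\[
D_Xu=(X_1u,\dots,X_mu)=\Sigma^u|D_Xu|
\]
the resulting $\R^{\ell\times m}$-valued measure and its polar decomposition, and by $D^s_Xu$ its singular part. A change of $\vol$ only multiplies $D_Xu$ by a smooth positive function.

Let $\Lie_x\subset T_xM$ be the span at $x$ of the $X_i$ and their iterated brackets. \textit{H\"ormander's condition} requires that $\Lie_x=T_xM$ for all $x$. Every sub-Riemannian structure is locally generated by such a family, and for scalar $u$ the measure $|D_Xu|$ is then the total variation with respect to the Carnot--Carath\'eodory distance \cite{AGM}.

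%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rank-one theorem under a lower Ricci bound}\label{sec:RCD}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $C$ denotes absolute constants.

\subsection{A refined Kato inequality and a perturbation of the norm}
Let $\calH$ be a separable real Hilbert space with orthonormal basis $(e_\alpha)$. For $A=(p_1,p_2)\in\calH^2$ we consider the Gram matrix $G(A):=(\ip{p_i}{p_j})_{i,j}$ and set
\[
\rho:=|A|=\sqrt{\tr G},\qquad \sigma(A):=\min_{|\xi|=1}|\xi_1p_1+\xi_2p_2|,\qquad J(A):=\frac{\det G}{(\tr G)^2}\quad(A\ne0).
\]
The eigenvalues of $G$ are $\sigma^2\le\rho^2-\sigma^2$, so that
\begin{equation}\label{eq:J}
\frac{\sigma^2}{2\rho^2}\le J\le\frac{\sigma^2}{\rho^2}.
\end{equation}
Given symmetric Hilbert--Schmidt operators $H_1,H_2$ on $\calH$, we put
\begin{equation}\label{eq:Valpha}
V_\alpha:=(H_1e_\alpha,H_2e_\alpha)\in\calH^2 .
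\end{equation}
In the application, $A$ is a pair of gradients and the $V_\alpha$ are its covariant derivatives. The next lemma says that a pair of rank two cannot change its length without also changing its direction.

\begin{lemma}[Refined Kato inequality]\label{lem:Kato}
Let $A\neq0$ and write $V_\alpha=r_\alpha A/\rho+W_\alpha$ with $W_\alpha\perp A$. Then
\[
J(A)\sum_\alpha r_\alpha^2\le2\sum_\alpha|W_\alpha|^2 .
\]
\end{lemma}

\begin{proof}
Let $q:=H_1p_1+H_2p_2$ and $|H|^2:=|H_1|^2+|H_2|^2=\sum_\alpha|V_\alpha|^2$. Then $r_\alpha=\ip q{e_\alpha}/\rho$. For a unit vector $e\in\calH$, the symmetry of $H_j$ and the Cauchy--Schwarz inequality give
\[
\ip qe^2=\Big(\sum_j\big\langle H_j,\tfrac12(e\otimes p_j+p_j\otimes e)\big\rangle\Big)^2\le\frac{|H|^2}2\sum_j\big(|p_j|^2+\ip e{p_j}^2\big).
\]
The sum $\sum_j\ip e{p_j}^2$ is at most the largest eigenvalue $\rho^2-\sigma^2$ of $G$. Hence $|q|^2\le|H|^2(\rho^2-\sigma^2/2)$, and by \eqref{eq:J},
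\[
\sum_\alpha|W_\alpha|^2=|H|^2-\frac{|q|^2}{\rho^2}\ge\frac{\sigma^2}{2\rho^2}|H|^2\ge\frac J2\sum_\alpha r_\alpha^2 .\qedhere
\]
\end{proof}

Fix a smooth convex function $h_1$ with $h_1(r)=0$ for $r\le1$ and $h_1(r)=r-2$ for $r\ge3$. For $0<\delta\le\lambda$ and $\varepsilon\ge0$, let $h(r):=\lambda h_1(r/\lambda)$ and $\rho_\delta:=\sqrt{\rho^2+\delta^2}$, and define
\begin{equation}\label{eq:F}
\Psi_\lambda:=h(\rho)J,\qquad F:=\rho_\delta-\delta-\varepsilon\Psi_\lambda ,
\end{equation}
with $\Psi_\lambda=0$ for $\rho\le\lambda$. These are smooth functions of $A$, and also smooth functions of $G$ near the cone of positive semidefinite matrices. We denote by $B=B(G)$ the gradient of $F$ with respect to $G$, which is a symmetric $2\times2$ matrix, and by $D^2F(A)$ the second differential with respect to $A$. Since $h(\rho)\ge\rho/3$ for $\rho\ge3\lambda$, it follows from \eqref{eq:J} that
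\begin{equation}\label{eq:sigmaPsi}
\sigma\le3\lambda+\sqrt{6\rho\Psi_\lambda}\quad\text{on }\calH^2 .
\end{equation}

\begin{lemma}\label{lem:Bellman}
There is an absolute constant $\varepsilon_0>0$ such that the following holds for $0\le\varepsilon\le\varepsilon_0$, $0<\delta\le\lambda$ and $A\in\calH^2$.
\begin{enumerate}[label=(\roman*)]
\item All entries of $2\rho_\delta B-I$ have modulus at most $1/2$.
\item For $V_\alpha$ as in \eqref{eq:Valpha}, one has $\sum_\alpha D^2F(A)[V_\alpha,V_\alpha]\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\rho_\delta$ is convex in $A$, and its gradient with respect to $G$ is $I/(2\rho_\delta)$. This settles the case $\rho\le\lambda$. Let $\rho>\lambda$, so that $\rho_\delta\le\sqrt2\rho$. We shall use that $0\le h\le\rho$, $0\le h'\le1$ and $0\le\rho h''\le C$.

(i) As a function of $G$, the function $J$ is homogeneous of degree zero. Its first and second derivatives at a positive semidefinite $G$ are thus bounded by $C\rho^{-2}$ and $C\rho^{-4}$. Consequently, the gradient of $\Psi_\lambda$ with respect to $G$ is bounded by $C/\rho$, and (i) holds for small $\varepsilon_0$.

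(ii) By the same bounds and the chain rule, $|D^2J(A)|\le C\rho^{-2}$. Let $V=rA/\rho+W$ with $W\perp A$. Since $|A+\tau W|\ge\rho$, the nonnegative function $\tau\mapsto J(A+\tau W)$ has second derivative at most $C|W|^2\rho^{-2}$ on all of $\R$. Taylor's formula therefore yields
\[
|DJ(A)[W]|\le C\sqrt J\,|W|/\rho .
\]
By homogeneity, $DJ(A)[A]=0$ and $D^2J(A)[A,\cdot\,]=-DJ(A)$. Hence
\[
D^2\Psi_\lambda(A)[V,V]=\Big(h''r^2+\frac{h'}\rho|W|^2\Big)J+2\Big(h'-\frac h\rho\Big)r\,DJ(A)[W]+h\,D^2J(A)[W,W],
\]
which is bounded in modulus by $C(Jr^2+|W|^2)/\rho$. Summing over $\alpha$ and applying Lemma~\ref{lem:Kato}, we get
\[
\sum_\alpha\big|D^2\Psi_\lambda(A)[V_\alpha,V_\alpha]\big|\le\frac C\rho\sum_\alpha|W_\alpha|^2 .
\]
On the other hand,
\[
D^2\rho_\delta(A)[V,V]=\frac{|V|^2}{\rho_\delta}-\frac{r^2\rho^2}{\rho_\delta^3}\ge\frac{|W|^2}{\sqrt2\rho},
\]
and (ii) follows for small $\varepsilon_0$.
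\end{proof}

\subsection{Monotonicity along the heat flow}
For the rest of the section, $(\calX,d,\mm)$ is an $\RCD(K,\infty)$ space. The following lemma is known (cf.\ \cite{GH,BG}), and we include its short proof.

\begin{lemma}\label{lem:heatBV}
Let $v\in BV(\calX)\cap L^\infty$. Then $|\nabla P_tv|\le e^{\kappa t}P_t|Dv|$ for $t>0$, and
\[
\big\||\nabla P_tv|-P_t|Dv|\big\|_{L^1}\to0\quad\text{as }t\downarrow0.
\]
\end{lemma}

\begin{proof}
Take $v_n$ as in \ref{B2}. Then $v_n\to v$ in $L^2$, hence $P_tv_n\to P_tv$ in $W^{1,2}$. For $0\le\varphi\in L^2\cap L^\infty$, properties \ref{R1} and \ref{R2} give
\[
\int\varphi|\nabla P_tv|\dd\mm\le e^{\kappa t}\lim_n\int P_t\varphi\,\lip v_n\dd\mm=e^{\kappa t}\int\varphi\,P_t|Dv|\dd\mm .
\]
This is the first claim. By \ref{B1}, $\liminf_{t\downarrow0}\int|\nabla P_tv|\dd\mm\ge|Dv|(\calX)$. Thus the integral of the nonnegative function $e^{\kappa t}P_t|Dv|-|\nabla P_tv|$ tends to zero.
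\end{proof}

For bounded $u\in BV(\calX;\R^2)$ and $t>0$ we write
\[
A_t:=(\nabla P_tu^1,\nabla P_tu^2)\quad\text{and}\quad\mathscr V(t):=\int|A_t|\dd\mm .
\]
By Lemma~\ref{lem:heatBV}, the function $\mathscr V$ is bounded on bounded intervals.

\begin{proposition}[Monotonicity]\label{prop:mono}
For $0<s<t$, $\lambda>0$ and $0\le\varepsilon\le\varepsilon_0$ one has
\begin{equation}\label{eq:mono}
\mathscr V(t)-\varepsilon\int\Psi_\lambda(A_t)\dd\mm\le\mathscr V(s)-\varepsilon\int\Psi_\lambda(A_s)\dd\mm+2\kappa\int_s^t\mathscr V(\tau)\dd\tau .
\end{equation}
\end{proposition}

\begin{proof}
Let $0<\delta\le\lambda$ and let $F$ be as in \eqref{eq:F}. For $\tau\in[s,t]$ put $f_i:=P_\tau u^i$, $H_i:=\Hess f_i$, $G:=G(A_\tau)$ and $B:=B(G)$.

\smallskip
\textit{Step 1) The function $\tau\mapsto\int F(A_\tau)\dd\mm$ is of class $C^1$, with derivative $2\int\sum_{i,j}B_{ij}\ip{\nabla f_i}{\nabla\Delta f_j}\dd\mm$.}

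\textit{Proof of Step 1).} The curves $\tau\mapsto f_i$ are $C^1$ in $W^{1,2}$, with derivative $\Delta f_i$. Hence $\tau\mapsto G$ is $C^1$ in $L^1$, and it is bounded in $L^\infty$ by \ref{R1}. Since $F$ is a smooth function of $G$ that vanishes at $G=0$, the claim follows from the mean value theorem and dominated convergence.

\smallskip
\textit{Step 2) This derivative is at most $2\kappa\mathscr V(\tau)$.}

\textit{Proof of Step 2).} We have $B=\sum_\xi b_\xi\,\xi\otimes\xi$, where $\xi$ runs through $(1,0)$, $(0,1)$, $(1,\pm1)$ and
\[
b_{(1,0)}=B_{11}-\frac1{4\rho_\delta},\qquad b_{(0,1)}=B_{22}-\frac1{4\rho_\delta},\qquad b_{(1,\pm1)}=\frac1{8\rho_\delta}\pm\frac{B_{12}}2 .
\]
These coefficients are nonnegative by Lemma~\ref{lem:Bellman}(i). They are smooth functions of $G\in W^{1,2}\cap L^\infty$, so they lie in $W^{1,2}\cap L^\infty$ up to additive constants. We apply \eqref{eq:Bochner} to $\xi_1f_1+\xi_2f_2$ with $b=b_\xi$ and sum over $\xi$. This gives
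\[
\frac d{d\tau}\int F(A_\tau)\dd\mm\le-\int\sum_{i,j}\Big(\ip{\nabla B_{ij}}{\nabla G_{ij}}+2B_{ij}\ip{H_i}{H_j}\Big)\dd\mm+2\kappa\int\sum_{i,j}B_{ij}G_{ij}\dd\mm .
\]
Fix a point and let $V_\alpha$ be as in \eqref{eq:Valpha}. By the product rule in \ref{R3},
\[
G_{ij}(A_\tau+\theta V_\alpha)=G_{ij}+\theta\ip{\nabla G_{ij}}{e_\alpha}+\theta^2\ip{H_ie_\alpha}{H_je_\alpha}\quad\text{for }\theta\in\R.
\]
By the chain rule, the first integrand thus equals $\sum_\alpha D^2F(A_\tau)[V_\alpha,V_\alpha]$, which is nonnegative by Lemma~\ref{lem:Bellman}(ii). Moreover, Lemma~\ref{lem:Bellman}(i) gives $B\le I/\rho_\delta$, so the second integrand is at most $|A_\tau|$.

\smallskip
It remains to integrate over $[s,t]$ and to let $\delta\downarrow0$, using that $0\le\rho_\delta-\delta\le\rho$.
\end{proof}

\subsection{Absolute continuity of the minimal variation}
For $\varepsilon=0$, Proposition~\ref{prop:mono} says that $\mathscr V(t)-2\kappa\int_0^t\mathscr V$ is nonincreasing. Hence $\mathscr V(0):=\lim_{t\downarrow0}\mathscr V(t)$ exists and is finite, and the \textit{deficit}
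\[
\mathscr D(t):=\mathscr V(0)-\mathscr V(t)+2\kappa\int_0^t\mathscr V(\tau)\dd\tau\ge0
\]
tends to zero as $t\downarrow0$. If $K\ge0$, it is the variation lost up to time $t$.

\begin{theorem}[Quantitative rank-one theorem]\label{thm:quant}
There is an absolute constant $C$ with the following property. Let $(\calX,d,\mm)$ be an $\RCD(K,\infty)$ space, let $u\in BV(\calX;\R^2)$ be bounded, and let $t,\lambda>0$ be such that $|A_t|\le\lambda$ almost everywhere. Then for every Borel set $E\subset\calX$,
\begin{equation}\label{eq:quant}
|Du|_{\min}(E)\le3\lambda\,\mm(E)+C\sqrt{\mathscr V(0)\,\mathscr D(t)} .
\end{equation}
One may always take $\lambda=e^{\kappa t}t^{-1/2}\|u\|_\infty$.
\end{theorem}

\begin{proof}
The last assertion follows from \ref{R1}. By outer regularity of $\mm$, we may assume that $E$ is open. Since $\Psi_\lambda(A_t)=0$, Proposition~\ref{prop:mono} gives
\[
\limsup_{s\downarrow0}\int\Psi_\lambda(A_s)\dd\mm\le\mathscr D(t)/\varepsilon_0 .
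\]
By \eqref{eq:sigmaPsi} and the Cauchy--Schwarz inequality, $\limsup_{s\downarrow0}\int_E\sigma(A_s)\dd\mm$ is therefore bounded by the right-hand side of \eqref{eq:quant}, with $C=\sqrt{6/\varepsilon_0}$. It remains to show that
\begin{equation}\label{eq:lower}
|Du|_{\min}(E)\le\liminf_{s\downarrow0}\int_E\sigma(A_s)\dd\mm .
\end{equation}
Let $\theta>0$ and let $S$ be a finite $\theta$-dense subset of the unit circle. For $\xi\in S$ we have $P_s|D(\xi\cdot u)|\ge P_s|Du|_{\min}$. Hence
\[
\sigma(A_s)+\theta|A_s|\ge\min_{\xi\in S}|\nabla P_s(\xi\cdot u)|\ge P_s|Du|_{\min}-\sum_{\xi\in S}\Big||\nabla P_s(\xi\cdot u)|-P_s|D(\xi\cdot u)|\Big| .
\]
The last sum tends to zero in $L^1$ by Lemma~\ref{lem:heatBV}, and $(P_s|Du|_{\min})\mm$ converges weakly to $|Du|_{\min}$ by \ref{R1}. Integrating over the open set $E$, we obtain \eqref{eq:lower} up to the error $\theta\mathscr V(0)$, and $\theta$ was arbitrary.
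\end{proof}

\begin{theorem}[Rank-one theorem on $\RCD(K,\infty)$ spaces]\label{thm:RCD}
Let $(\calX,d,\mm)$ be an $\RCD(K,\infty)$ space with $K\in\R$, and let $\ell\geq1$. Then every $u\in BV(\calX;\R^\ell)$ has the rank-one property.
\end{theorem}

\begin{proof}
By Remark~\ref{rmk:pairs}, we may take $\ell=2$ and have to show that $|Du|_{\min}(E)=0$ whenever $\mm(E)=0$. For bounded $u$, let $t\downarrow0$ in \eqref{eq:quant}. In general, let $u_R$ be the componentwise truncation of $u$. By \ref{B1},
\[
|Du|_{\min}\le|Du_R|_{\min}+|D(u^1-u^1_R)|+|D(u^2-u^2_R)| .
\]
The first term on the right vanishes on $E$, and the masses of the other two tend to zero as $R\to\infty$ by \ref{B3}.
\end{proof}

Multiplication by Lipschitz cut-offs extends the theorem to functions of locally bounded variation on open subsets of $\calX$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singular parts of measures and subelliptic equations}\label{sec:singular}
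%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now turn to vector fields. Since the rank-one theorem is local, the following setting will be sufficient.

\begin{assumption}\label{ass:closed}
The manifold $M$ is closed and connected, and the smooth vector fields $X_1,\dots,X_m$ satisfy H\"ormander's condition.
\end{assumption}

Let $\Op_j$ be the space of linear combinations, with smooth coefficients, of products of at most $j$ of the fields $X_i$. This space is stable under formal adjoints, one has $\Op_i\Op_j\subset\Op_{i+j}$, and the commutator of an element of $\Op_j$ with a smooth function lies in $\Op_{j-1}$. Let $L:=\sum_iX_i^*X_i$ be the sub-Laplacian. From now on $P_t:=e^{-tL}$, and $p_t(x,y)$ is its smooth symmetric kernel.

Under Assumption~\ref{ass:closed}, the Carnot--Carath\'eodory distance $d$ induces the topology of $M$, and $\vol$ is doubling \cite{NSW}. By the estimates of Jerison and S\'anchez-Calle \cite{JSC}, for $0<t\le1$ and $D\in\Op_j$ acting in either variable,
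\begin{equation}\label{eq:Gauss}
p_t(x,y)\ge\frac{e^{-Cd(x,y)^2/t}}{C|B(x,\sqrt t)|}\qquad\text{and}\qquad|Dp_t(x,y)|\le C_D\,t^{-j/2}\,\frac{e^{-d(x,y)^2/(C_Dt)}}{|B(x,\sqrt t)|}.
\end{equation}
Together with doubling and Schur's test, this gives
\begin{equation}\label{eq:L1L2}
\int_M\Big(1+\frac{d(x,y)}{\sqrt t}\Big)|D_yp_t(x,y)|\dd\vol(x)\le C_Dt^{-j/2},\qquad\|DP_t\|_{L^2\to L^2}\le C_Dt^{-j/2}.
\end{equation}
For a finite signed measure $\nu$ we use the maximal functions
\[
\calM\nu(x):=\sup_{B\ni x}\frac{|\nu|(B)}{|B|}\qquad\text{and}\qquad\calN\nu(x):=\sup_{0<t\le1/2}|P_t\nu(x)|,
\]
where $B$ runs through the open balls. By \eqref{eq:Gauss} we have $\calN\nu\le C\calM\nu$, and $\calM\nu\le C\calN\nu$ if $\nu\ge0$. In particular, both operators are bounded on $L^2$ and of weak type $(1,1)$ on measures. Singular parts will be measured by
\[
[f]:=\limsup_{\lambda\to\infty}\lambda\,|\{|f|>\lambda\}| .
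\]
This quantity vanishes for $f\in L^1$ and satisfies $[f_1+\dots+f_n]\le n([f_1]+\dots+[f_n])$. If a sublinear operator $T$ is bounded on $L^2$ and of weak type $(1,1)$ on measures, then
\begin{equation}\label{eq:weaksing}
[T\nu]\le C|\nu^s|(M),
\end{equation}
because $\nu-\nu^s$ is the sum of a bounded function and a function of arbitrarily small $L^1$-norm. For the maximal function this can be reversed.

\begin{lemma}\label{lem:reverse}
Under Assumption~\ref{ass:closed}, every finite measure $\nu\ge0$ satisfies $\nu^s(M)\le C[\calN\nu]$.
\end{lemma}

\begin{proof}
Let $Z$ be a nullset that carries $\nu^s$. For large $\lambda$ there is an open set $U\ne M$ that contains $Z\cup\{\calM\nu>\lambda\}$ and satisfies $|U|\le|\{\calM\nu>\lambda\}|+\lambda^{-2}$. Among the balls $B(x,d(x,M\setminus U))$ with $x\in U$, choose disjoint balls $B_i$ such that the balls $5B_i$ cover $U$. Each $5B_i$ meets $M\setminus U$, so $\nu(5B_i)\le\lambda|5B_i|\le C\lambda|B_i|$. Hence $\nu^s(M)\le\nu(U)\le C\lambda|U|$. Now let $\lambda\to\infty$ and use that $\calM\nu\le C\calN\nu$.
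\end{proof}

\begin{theorem}[Domination of singular parts]\label{thm:singular}
Suppose that Assumption~\ref{ass:closed} holds, and let $k\ge1$ and $D_1,\dots,D_n\in\Op_{2k}$. There is a constant $C$ with the following property. If $\phi$, $e_a$ and $\gamma_b$ are finite signed measures such that
\begin{equation}\label{eq:PDE}
L^k\phi=\sum_{a=1}^nD_ae_a+\sum_bR_b\gamma_b
\end{equation}
for some finite family of operators $R_b\in\Op_{2k-1}$, then $|\phi^s|\le C\sum_a|e_a^s|$ as measures.
\end{theorem}

\begin{proof}
For $D\in\Op_{2k}$, a measure $e$ and $0<t\le1/2$, set
\[
T^D_te:=\int_0^{1/2}\tau^{k-1}P_{t+\tau}De\dd\tau\qquad\text{and}\qquad T^D_*e:=\sup_{0<t\le1/2}|T^D_te| .
\]
The kernel of $T_t^D$ is the smooth function $K_t(x,y)=\int_0^{1/2}\tau^{k-1}D_y^*p_{t+\tau}(x,y)\dd\tau$. Since $\tau\le t+\tau\le1$,
\begin{equation}\label{eq:supK}
\sup_t|K_t(x,y)|\le\int_0^1\tau^{k-1}|D_y^*p_\tau(x,y)|\dd\tau,
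\end{equation}
and the analogous bound holds for differences in $y$. If $D\in\Op_{2k-1}$, then \eqref{eq:L1L2} and \eqref{eq:supK} show that $T_*^De\in L^1$.

\smallskip
\textit{Step 1) For $D\in\Op_{2k}$, the operator $T_*^D$ is bounded on $L^2$.}

\textit{Proof of Step 1).} Let $Q_\tau:=\tau^k(D^*P_\tau)^*$, which is the bounded extension of $\tau^kP_\tau D$. For $0<\tau\le\tau'\le1/2$ and $\theta:=(\tau+\tau')/2$ we have
\[
Q_\tau Q_{\tau'}^*=(\tau\tau')^kP_\tau(DD^*P_{\tau'})\qquad\text{and}\qquad Q_\tau^*Q_{\tau'}=(\tau\tau')^k(D^*P_\theta)(D^*P_\theta)^* .
\]
By \eqref{eq:L1L2}, both operators have norm at most $C(\tau/\tau')^k$. The Cotlar--Stein lemma \cite[Chapter VII]{Ste}, applied to the integrals of $Q_\tau\,d\tau/\tau$ over dyadic intervals, shows that the operators $S_j:=\int_{2^{-j}}^{1/2}Q_\tau\,d\tau/\tau$ are uniformly bounded on $L^2$. For $e\in L^2$ we have $P_tS_je\to T^D_te$ pointwise, so that $T_*^De\le\liminf_j\calN(S_je)$. The claim follows from Fatou's lemma.

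\smallskip
\textit{Step 2) For $D\in\Op_{2k}$ and every finite measure $e$, one has $[T_*^De]\le C_D|e^s|(M)$.}

\textit{Proof of Step 2).} Let $r:=d(y,y')>0$. For $0<\tau\le1$ we claim that
\[
\int_{\{d(\cdot,y)>2r\}}|D_y^*p_\tau(x,y)-D_y^*p_\tau(x,y')|\dd\vol(x)\le C\tau^{-k}\min\Big(\frac{\sqrt\tau}r,\frac r{\sqrt\tau}\Big).
\]
The first bound follows by applying \eqref{eq:L1L2} to each of the two terms. For the second, integrate along a horizontal curve of length at most $2r$ from $y$ to $y'$ and apply \eqref{eq:L1L2} to $X_iD^*$. By \eqref{eq:supK} for differences, we conclude that
\[
\int_{\{d(\cdot,y)>2r\}}\sup_t|K_t(x,y)-K_t(x,y')|\dd\vol(x)\le C .
\]
Let $t:M\to(0,1/2]$ be a Borel function with finitely many values. The linear operator with the bounded kernel $K_{t(x)}(x,y)$ is bounded on $L^2$ by Step 1, and it satisfies the integral condition just proved. By the Calder\'on--Zygmund theorem on doubling spaces \cite[Chapter III]{CW}, it is of weak type $(1,1)$, with a constant independent of $t(\cdot)$. As the kernel is continuous in $y$, this bound extends to measures by weak approximation. Choosing $t(x)$ to maximize $|T^D_te(x)|$ over a finite set of times, and exhausting the rational times, we find that $T^D_*$ is of weak type $(1,1)$ on measures. Now apply \eqref{eq:weaksing}.

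\smallskip
\textit{Step 3) If \eqref{eq:PDE} holds, then}
\begin{equation}\label{eq:global}
(\phi^+)^s(M)\le C(\phi^-)^s(M)+C\sum_a|e_a^s|(M),
\end{equation}
\textit{where $C$ does not depend on the operators $R_b$.}

\textit{Proof of Step 3).} Taylor's formula for $\tau\mapsto P_{t+\tau}\phi$ at $\tau=1/2$ reads
\[
P_t\phi=\sum_{j<k}\frac{2^{-j}}{j!}L^jP_{t+1/2}\phi+\frac1{(k-1)!}\int_0^{1/2}\tau^{k-1}P_{t+\tau}L^k\phi\dd\tau .
\]
The sum is bounded uniformly for $0<t\le1/2$. Inserting \eqref{eq:PDE}, we get $\calN\phi\le g+\sum_aT_*^{D_a}e_a$ for some $g\in L^1$. Hence $[\calN\phi]\le C\sum_a|e_a^s|(M)$ by Step 2. Since $\calN\phi^+\le\calN\phi+\calN\phi^-$, the claim follows from Lemma~\ref{lem:reverse} for $\phi^+$ and from \eqref{eq:weaksing} for $\phi^-$.

\smallskip
\textit{Step 4) Localization.} Let $\chi\ge0$ be smooth. Commutators with $\chi$ lower the order, so $\chi\phi$ satisfies an equation of the form \eqref{eq:PDE} with the same $D_a$ and with $\chi e_a$ in place of $e_a$. Applying \eqref{eq:global} for all such $\chi$, we obtain $(\phi^+)^s\le C(\phi^-)^s+C\sum_a|e_a^s|$ as measures. The first term on the right can be dropped, since $\phi^+$ and $\phi^-$ are mutually singular. The same argument applies to $-\phi$.
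\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rank-one theorem on sub-Riemannian manifolds}\label{sec:SR}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A compatibility identity}
Let $m\ge2$. Every $2\times m$ matrix of rank two can be brought into the form $I_{2,m}:=(I_2\,|\,0)$ by a linear change of the vector fields. For $u\in BV_{X,\rm loc}(M;\R^2)$ we therefore consider the measures
\begin{equation}\label{eq:phi}
\phi:=X_1u^1\qquad\text{and}\qquad e_{ij}:=X_iu^j-\delta_{ij}\phi\quad(1\le i\le m,\ j=1,2).
\end{equation}
The $e_{ij}$ are the entries of $D_Xu-I_{2,m}\phi$. Our aim is to express $L^k\phi$ through their derivatives.

\begin{example}
In the first Heisenberg group, the relations $[X_1,[X_1,X_2]]=[X_2,[X_2,X_1]]=0$ give
\[
(X_1^2+X_2^2)\phi=(2X_1X_2-X_2X_1)e_{12}+(2X_2X_1-X_1X_2)e_{21}-X_1^2e_{22}.
\]
\end{example}

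For the general case, fix $s\ge1$. Let $\mathcal T$ be the free associative real algebra on $x_1,\dots,x_m$, graded by degree. Let $\mathcal I$ be the two-sided ideal generated by the iterated commutators of length $s+1$ of the $x_i$, and consider the graded algebra $\calU:=\mathcal T/\mathcal I$. In the free left module $\calU\mathsf u^1\oplus\calU\mathsf u^2$ we set $\mathsf e_{ij}:=x_i\mathsf u^j-\delta_{ij}x_1\mathsf u^1$. The conjugation argument in the next proof is borrowed from the theory of integrable modules, see \cite[Chapter 3]{Kac}.

\begin{lemma}\label{lem:algebra}
There is $n_0=n_0(m,s)$ such that for every homogeneous $p\in\calU$ of degree $n\ge n_0$ there are homogeneous $q_{ij}\in\calU$ of degree $n$ with
\[
p\,x_1\mathsf u^1=\sum_{i,j}q_{ij}\mathsf e_{ij}.
\]
\end{lemma}

\begin{proof}
We work in the quotient by the submodule generated by the $\mathsf e_{ij}$, which is a graded module. There we have $\mathsf f:=x_1\mathsf u^1=x_2\mathsf u^2$, $x_1\mathsf u^2=0$, and $x_i\mathsf u^1=0$ for $i\ne1$. It suffices to show that $\mathsf W:=\calU\mathsf f$ is finite-dimensional. Indeed, its homogeneous components of large degree then vanish, so $p\,x_1\mathsf u^1$ is a combination of the $\mathsf e_{ij}$, and we may keep only the terms of degree $n+1$.

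Let $\mathfrak g\subset\calU$ be the Lie algebra generated by the $x_i$. It is nilpotent and finite-dimensional. Let $S$ be the set of those $z\in\mathfrak g$ that act locally nilpotently on $\mathsf W$, meaning that each element of $\mathsf W$ is annihilated by some power of $z$.

\smallskip
\textit{Step 1) Each $x_i$ belongs to $S$.}

\textit{Proof of Step 1).} We have $\mathsf W\subset\calU\mathsf u^1\cap\calU\mathsf u^2$, and $x_i\mathsf u^j=0$ for at least one $j$. For this $j$ and every $q\in\calU$, induction on $r$ gives $x_i^rq\,\mathsf u^j=(\mathrm{ad}_{x_i}^rq)\,\mathsf u^j$. The derivation $\mathrm{ad}_{x_i}$ is nilpotent on the generators of $\calU$. By the Leibniz rule, $\mathrm{ad}_{x_i}^rq=0$ for large $r$.

\smallskip
\textit{Step 2) The set $S$ spans $\mathfrak g$.}

\textit{Proof of Step 2).} Let $z,w\in S$ and $\tau\in\R$. Then $e^{\tau z}$ is a well-defined linear automorphism of $\mathsf W$, and the element $e^{\tau\,\mathrm{ad}_z}w\in\mathfrak g$ acts on $\mathsf W$ as $e^{\tau z}we^{-\tau z}$. It therefore belongs to $S$. Differentiating at $\tau=0$, we find that $[z,w]\in\operatorname{span}S$. Thus $\operatorname{span}S$ is a subalgebra, and it contains the generators.

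\smallskip
Choose a basis $z_1,\dots,z_r$ of $\mathfrak g$ in $S$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in this basis span $\calU$, so that $\mathsf W=\R[z_1]\cdots\R[z_r]\,\mathsf f$. Applied to a finite-dimensional subspace of $\mathsf W$, each $\R[z_i]$ produces a finite-dimensional subspace. Hence $\dim\mathsf W<\infty$.
\end{proof}

\begin{proposition}\label{prop:Korn}
Suppose that Assumption~\ref{ass:closed} holds and that $m\ge2$. Then there is a constant $C$ such that for every $u\in BV_{X,\rm loc}(M;\R^2)$, the measures in \eqref{eq:phi} satisfy $|\phi^s|\le C\sum_{i,j}|e_{ij}^s|$.
\end{proposition}

\begin{proof}
By compactness, there is $s$ such that the brackets of length at most $s$ span $TM$. Using a partition of unity, we can write every bracket of length $s+1$ as a combination of these with smooth coefficients, so it lies in $\Op_s$. The substitution $x_i\mapsto X_i$ therefore maps homogeneous elements of $\mathcal I$ of degree $n+1$ into $\Op_n$.

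Choose $k\ge1$ with $2k\ge n_0(m,s)$, and apply Lemma~\ref{lem:algebra} to $p:=(-\sum_ix_i^2)^k$. Lifting the $q_{ij}$ to homogeneous elements of $\mathcal T$, we obtain
\[
p\,x_1\mathsf u^1=\sum_{i,j}q_{ij}\mathsf e_{ij}+r_1\mathsf u^1+r_2\mathsf u^2\quad\text{in }\mathcal T\mathsf u^1\oplus\mathcal T\mathsf u^2,
\]
where $r_1,r_2\in\mathcal I$ are homogeneous of degree $2k+1$. Substituting $X_i$ for $x_i$ and $u^j$ for $\mathsf u^j$ gives the distributional identity
\[
L^k\phi=\sum_{i,j}q_{ij}(X)e_{ij}+r_1(X)u^1+r_2(X)u^2+\big(L^k-p(X)\big)\phi .
\]
Here $q_{ij}(X),r_j(X)\in\Op_{2k}$. Moreover, $L^k-p(X)\in\Op_{2k-1}$, because $X_i^*+X_i$ is multiplication by a smooth function. Since $u^1$ and $u^2$ have no singular part, Theorem~\ref{thm:singular} yields the claim.
\end{proof}

\subsection{The rank-one theorem under H\"ormander's condition}
We can now remove the compactness assumption and the normalization of the polar.

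\begin{theorem}[Rank-one theorem on sub-Riemannian manifolds]\label{thm:SR}
Let $X_1,\dots,X_m$ be smooth vector fields satisfying H\"ormander's condition on a smooth manifold $M$, and let $u\in BV_{X,\rm loc}(M;\R^\ell)$. Then $\Sigma^u(x)$ has rank one for $|D_X^su|$-almost every $x\in M$.
\end{theorem}

\begin{proof}
The polar has unit norm, so we have to exclude that its rank is at least two. Passing to pairs of components, we may take $\ell=2$ and $m\ge2$.

\smallskip
\textit{Step 1) It suffices to prove the theorem under Assumption~\ref{ass:closed}.}

\textit{Proof of Step 1).} Let $B_r$ denote Euclidean balls in a chart around a given point. We may assume that $\vol$ is Lebesgue measure on $B_4$, and we regard $B_4$ as a subset of a flat torus. Take $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and $\chi_1\in C^\infty_c(B_4)$ with $\chi_1=1$ on $B_3$. Let $\chi_2$ be smooth with $\chi_2=0$ on $B_1$ and $\chi_2=1$ outside $B_2$. The fields $\chi_1X_i$ and $\chi_2\partial_j$ together satisfy H\"ormander's condition on the torus, and $\chi u$ has bounded variation along them. On $B_{1/2}$, its derivative is $D_Xu$ with some zero columns added. Countably many such balls cover $M$.

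\smallskip
\textit{Step 2) Under Assumption~\ref{ass:closed}, every $A\in\R^{2\times m}$ of rank two has a neighborhood $\mathcal O$ such that $|D_X^su|(\{\Sigma^u\in\mathcal O\})=0$.}

\textit{Proof of Step 2).} Choose an invertible $m\times m$ matrix $Q$ with $AQ=I_{2,m}$. The fields $X_i':=\sum_lQ_{li}X_l$ satisfy H\"ormander's condition, and $D_{X'}u=\Sigma^uQ\,|D_Xu|$. Proposition~\ref{prop:Korn} for these fields gives
\[
|(\Sigma^uQ)_{11}|\le C\,\big|\Sigma^uQ-(\Sigma^uQ)_{11}I_{2,m}\big|\qquad|D_X^su|\text{-almost everywhere}.
\]
With $A$ in place of $\Sigma^u$, the left-hand side equals one and the right-hand side vanishes. The inequality thus fails on a neighborhood of $A$.

\smallskip
Countably many such neighborhoods cover the matrices of rank two.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vector fields without H\"ormander's condition}\label{sec:general}
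%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Foliations and real-analytic vector fields}
For arbitrary smooth vector fields $X_1,\dots,X_m$, let $\Omega_X$ be the set of points near which $\dim\Lie_x$ is constant. This set is open, and it is dense because the dimension is lower semicontinuous and bounded.

\begin{corollary}\label{cor:analytic}
Let $u\in BV_{X,\rm loc}(M;\R^\ell)$. Then $\Sigma^u$ has rank one $|D_X^su|$-almost everywhere in $\Omega_X$. If $M$ and the vector fields are real-analytic, then this holds $|D_X^su|$-almost everywhere in $M$.
\end{corollary}

\begin{proof}
Near a point of $\Omega_X$, Frobenius' theorem provides a relatively compact chart $U'\times U''\ni(x,y)$ in which the $X_i$ are tangent to the slices $U'\times\{y\}$ and satisfy H\"ormander's condition on each of them. We may assume that the slices have positive dimension and that $\vol=dx\,dy$. Disintegrate $|D_Xu|=\int\gamma_y\dd\pi(y)$ into probability measures $\gamma_y$ on $U'$, and set $\nu_y:=\Sigma^u(\cdot,y)\gamma_y$. Testing with products of functions of $x$ and of $y$ gives
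\[
\Big(\int\varphi\dd\nu_y\Big)\,\pi(dy)=\ip{D_X(u(\cdot,y))}{\varphi}\,dy
\]
for all $\varphi$ in a countable dense subset of $C_c^1(U')$. Since $\nu_y\ne0$ for $\pi$-almost every $y$, it follows that $\pi=g\,dy$ for some $g\in L^1(U'')$, and that $D_X(u(\cdot,y))=g(y)\nu_y$ for almost every $y$. Now let $E\subset U'\times U''$ be a Borel nullset on which $\Sigma^u$ has rank at least two. Almost every slice $E_y$ is a nullset, so $g(y)\gamma_y(E_y)=0$ by Theorem~\ref{thm:SR}. Hence $|D_Xu|(E)=0$, which proves the first claim.

In the analytic case, let $M$ be connected, and let $Z\supset M\setminus\Omega_X$ be the set where $\dim\Lie_x$ is not maximal. It is a proper analytic subset and thus a closed nullset. By Nagano's theorem \cite{Nag}, $\dim\Lie_x$ is constant along the integral curves of each $X_i$. We claim that $|X_iu|(Z)=0$. Near a point where $X_i\neq0$, the set $Z$ is the union of a negligible family of lines in a flow box, and the claim follows from the above disintegration for the single field $X_i$. If $Z'\subset Z\cap\{X_i=0\}$ is a compact subset of a chart, take cut-offs $0\le\chi_r\le1$ that equal one on $Z'$, are supported in its Euclidean $r$-neighborhood, and have gradient at most $C/r$. Then $X_i^*\chi_r$ is uniformly bounded, so that $(X_iu)(Z')=\lim_{r\downarrow0}\int u\,X_i^*\chi_r\dd\vol=0$. This proves the claim.
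\end{proof}

\subsection{A smooth counterexample}
For smooth vector fields, the conclusion of Corollary~\ref{cor:analytic} does not extend to the complement of $\Omega_X$.

\begin{theorem}\label{thm:counter}
There is $a\in C^\infty(\R)$ such that the linearly independent vector fields
\[
X_1=\partial_x,\qquad X_2=\partial_y+a(x)\partial_z
\]
on $\R^3$ admit a continuous $u\in BV_{X,\rm loc}(\R^3;\R^2)$ with $D_X^su=I_2\,\nu$ for some nonzero measure $\nu\ge0$. In particular, $\Sigma^u$ has rank two $|D^s_Xu|$-almost everywhere.
\end{theorem}

The measure $\nu$ will be the singular part of a Riesz product. Each factor is produced by an oscillation of $a$. A function of sufficiently high frequency in $z$ detects this oscillation however small its amplitude is, and this is why $a$ can be smooth.

\begin{proof}
By a \textit{segment} we mean a segment of length one parallel to the $z$-axis. By strict concavity,
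\[
q_0:=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+\tfrac12\cos\theta}\dd\theta<1,
\]
and we fix $q\in(q_0,1)$. We construct smooth functions $a_n:\R\to\R$, $u_n:\R^3\to\R^2$ and $w_n:\R^3\to(0,\infty)$ such that $a_n$, $w_n$, $1/w_n$ and the Euclidean gradients of $u_n$ and $w_n$ are bounded. We also construct decreasing sets $\Gamma_n\subset[0,1]$. Each of them is a finite union of disjoint compact intervals of total length greater than $1/2$, and $a_n$ is constant on each of these intervals. We start with $a_0=0$, $u_0=(x,y)$, $w_0=1$ and $\Gamma_0=[0,1]$, and we write
\[
Y_n:=\partial_y+a_n(x)\partial_z,\qquad E_n:=(\partial_xu_n,Y_nu_n)-w_nI_2,\qquad Z_n:=\{w_n\ge1\}\cap\big(\Gamma_n\times[0,1]^2\big).
\]

\smallskip
\textit{Step 1) The construction can be carried out so that for all $n\ge0$:}
\begin{enumerate}[label=(\alph*)]
\item $\|a_{n+1}-a_n\|_{C^n}+\|u_{n+1}-u_n\|_\infty+\|E_{n+1}-E_n\|_\infty\le2^{-n}$;
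\item $|\int_I(w_{n+1}-w_n)\dd z|\le2^{-n-2}$ \textit{for every segment $I$};
\item $\int_I\sqrt{w_n}\dd z\le q^n$ \textit{for every segment $I\subset\Gamma_n\times\R^2$};
\item $|\int_{Z_j}(w_{n+1}-w_n)\dd\vol|\le2^{-n-4}$ \textit{for $j\le n$}.
\end{enumerate}

\textit{Proof of Step 1).} Suppose that the objects with index at most $n$ are given. Choose $\chi\in C_c^\infty(\operatorname{int}\Gamma_n)$ with $0\le\chi\le1$ such that $\chi=1$ on a finite union $\Gamma'$ of compact intervals with $|\Gamma'|>1/2$. Choose a smooth $1$-periodic function $T$ with mean zero and $|T|\le1$ that equals $1$ and $-1$, respectively, on two compact intervals $I_+,I_-\subset(0,1)$. We take these intervals so long that $|\Gamma'|(|I_+|+|I_-|)>1/2$. Let $S$ be a primitive of $T$, which is periodic. For a large parameter $\lambda$ set
\[
a_{n+1}(x):=a_n(x)+e^{-\lambda}T(\lambda x),\qquad\theta:=\sqrt\lambda\,e^\lambda\big(z-a_n(x)y\big),
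\]
and define
\[
f:=\frac{\chi(x)}{2\lambda}S(\lambda x)\cos\theta,\qquad g:=\frac{\chi(x)}{2\sqrt\lambda}\sin\theta,\qquad\psi:=\frac{\chi(x)}2T(\lambda x)\cos\theta .
\]
Finally, put
\[
u_{n+1}:=u_n+w_n\,(f,g),\qquad w_{n+1}:=w_n(1+\psi),\qquad\Gamma_{n+1}:=\{x\in\Gamma':\lambda x\in(I_+\cup I_-)+\mathbb Z\}.
\]
Since $a_n'=0$ on the support of $\chi$ and $|\psi|\le1/2$, the boundedness requirements are preserved. The function $a_{n+1}$ is constant on each component of $\Gamma_{n+1}$, and $|\Gamma_{n+1}|>1/2$ for large $\lambda$.

For $x$ in the support of $\chi$ we have $\partial_x\theta=0$ and $Y_{n+1}\theta=\sqrt\lambda\,T(\lambda x)$. Hence, uniformly on $\R^3$,
\[
\partial_xf=\psi+O(\lambda^{-1}),\qquad Y_{n+1}f=O(\lambda^{-1/2}),\qquad\partial_xg=O(\lambda^{-1/2}),\qquad Y_{n+1}g=\psi .
\]
Moreover, $|f|+|g|=O(\lambda^{-1/2})$ and $(Y_{n+1}-Y_n)u_n=O(e^{-\lambda})$. The product rule now gives $E_{n+1}-E_n=O(\lambda^{-1/2})$. As $\|a_{n+1}-a_n\|_{C^n}=O(\lambda^ne^{-\lambda})$, property (a) holds for large $\lambda$.

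Along each segment, $\psi$ is a cosine of frequency $\sqrt\lambda e^\lambda$ and amplitude at most $1/2$. The amplitude equals $1/2$ if $x\in\Gamma_{n+1}$. Since $w_n$ and $\sqrt{w_n}$ are bounded and Lipschitz, it follows that, as $\lambda\to\infty$,
\[
\int_Iw_n\psi\dd z\to0\qquad\text{and}\qquad\int_I\sqrt{w_{n+1}}\dd z-q_0\int_I\sqrt{w_n}\dd z\to0 .
\]
The first convergence is uniform over all segments, and the second over all segments in $\Gamma_{n+1}\times\R^2$. For the same reason, $\psi\to0$ weakly$^*$ in $L^\infty(\R^3)$. Thus (b), (d), and (c) with index $n+1$ hold for large $\lambda$.

\smallskip
\textit{Step 2) The limit has the required properties.}

\textit{Proof of Step 2).} By (a), the $a_n$ converge to some $a\in C^\infty(\R)$, and $u_n$ and $E_n$ converge uniformly to continuous functions $u$ and $E$. By (b), $1/2\le\int_Iw_n\dd z\le3/2$ for all $n$ and all segments $I$. A subsequence of $w_n\vol$ therefore converges to a Radon measure $\mu\ge0$ in duality with $C_c(\R^3)$. We have $Y_nu_n=\partial_yu_n+\partial_z(a_nu_n)\to X_2u$ in the sense of distributions, and consequently
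\[
D_Xu=I_2\,\mu+E\,\vol .
\]
It remains to show that $\nu:=\mu^s$ is nonzero. By (c), $|Z_j|\le q^j$. Since $w_j\le\sqrt{w_j}$ where $w_j<1$, we also have
\[
\int_{Z_j}w_j\dd\vol\ge\int_{\Gamma_j\times[0,1]^2}\big(w_j-\sqrt{w_j}\big)\dd\vol\ge\frac14-q^j .
\]
By (d), $\int_{Z_j}w_n\dd\vol\ge1/8-q^j$ for all $n\ge j$. As $Z_j$ is compact, this gives $\mu(Z_j)\ge1/8-q^j$. The sets $Z_j\subset[0,1]^3$ have volume tending to zero, so $\mu$ is not absolutely continuous.
\end{proof}

\end{document}
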